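\documentclass[12pt, reqno, a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fJ}{\mathfrak J}

\begin{document}

\title[Identities of alternative algebras]{Finite bases of identities for alternative algebras over a field of characteristic $0$}
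\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every variety of alternative algebras over a field of characteristic $0$ is defined by finitely many identities. This solves the Specht problem for alternative algebras. The answer was known for solvable varieties and for finitely generated PI-algebras. The main step is to show that the tensor powers of a finitely generated relatively free alternative PI-superalgebra are Noetherian modules over a Lie algebra of derivations. As applications, we show that every T-space of the free alternative algebra is finitely generated and that every variety of alternative algebras has finite basic superrank.
\end{abstract}

\maketitle

\section{Introduction}

In 1987, A.\,R.~Kemer~\cite{Kemer} solved Specht's problem: every variety of associative algebras over a field of characteristic $0$ has a finite basis of identities.

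The same question arises for alternative algebras, a class that includes both the associative algebras and the octonions. In characteristics $2$ and $3$, solvable varieties without a finite basis were found by Yu.\,A.~Medvedev~\cite{Medvedev} and S.\,V.~Pchelintsev~\cite{Pchelintsev}. In 1985, U.\,U.~Umirbaev~\cite{Umirbaev} proved that solvable varieties are finitely based in all other characteristics. In 1991, A.\,V.~Iltyakov~\cite{Iltyakov} obtained a finite basis for every finitely generated alternative PI-algebra in characteristic $0$. An extension to finitely generated algebras over other fields is outlined in~\cite[Section~8.2]{BRV}. However, many varieties, including that of all alternative algebras, are not generated by a finitely generated algebra (see~\cite{KuzShest}), and the general problem in characteristic $0$ has remained open~\cite{Kuzmin}. The history of the subject is surveyed in~\cite{Drensky}. Here we solve the problem in the affirmative.

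In 2012, A.\,S.~Gordienko~\cite{Gordienko} showed how to study an algebra with an action, for instance of a Lie algebra by derivations, when the radical is invariant but there is no invariant Wedderburn--Mal'cev decomposition. One passes to a nonzero product with the maximal number of radical factors, and there an arbitrary splitting behaves like an equivariant one. He used this to compute the growth of codimensions. A similar situation arises for the Lie algebra of derivations that encodes substitutions in a relatively free algebra. We use the invariance of the radical of the multiplication algebra and of its minimal primes, and descend to a last nonzero product of these primes. On such an ideal a non-equivariant splitting produces derivations that act as multiplications by traces (Lemma~\ref{LemSquareZero}).

Several ideas are borrowed. The passage to finitely generated superalgebras is Kemer's, and the structure theory that we need is due to E.\,I.~Zel'manov and I.\,P.~Shestakov~\cite{ZelShest}. Realizing multiplications by substitutions is a standard device in the work of Yu.\,P.~Razmyslov, A.\,R.~Kemer, A.\,N.~Krasil'nikov, A.\,V.~Grishin and V.\,V.~Shchigolev. For polynomial algebras, tensor powers are known to be Noetherian over Lie algebras of vector fields~\cite{FKK, SST}. The proof in~\cite{FKK}, like our Lemma~\ref{LemMain}, uses the Artin--Rees lemma to lower the number of tensor factors.

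\section{Identities of alternative algebras and superalgebras}\label{SecDef}

Throughout, $F$ is a field of characteristic $0$. We write $(a,b,c)=(ab)c-a(bc)$, $[a,b]=ab-ba$ and $a\circ b=ab+ba$. An algebra is \textit{alternative} if its associator $(a,b,c)$ is skew-symmetric.

Let $\cA$ be the free alternative algebra without $1$ on $X=\{x_1,x_2,\ldots\}$. A \textit{T-space} is a subspace of $\cA$ invariant under all endomorphisms, and a \textit{T-ideal} is a T-space that is an ideal. T-ideals correspond to varieties. Denote by $\cD$ the ideal generated by all associators, so that $\cA/\cD$ is the free associative algebra.

\begin{theorem}\label{ThMain}
Every ascending chain of T-ideals of $\cA$ stabilizes. So does every ascending chain of T-spaces contained in $\cD$.
\end{theorem}

\begin{corollary}
Every variety of alternative algebras over a field of characteristic $0$ has a finite basis of identities.
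\end{corollary}

Theorem~\ref{ThMain} rests on two further results. Let $W$ be a direct sum of homogeneous polynomial representations of $GL(FX)$, for example a quotient of two T-spaces. It is determined by the $S_n$-modules $W_n$ of its elements multilinear in $x_1,\ldots,x_n$. We call $W$ \textit{small} if there exist $C,k\in\mathbb N$ such that, for all $n$, we have $\dim W_n\leqslant C^{n+1}$ and every irreducible constituent of $W_n$ corresponds to a partition $\lambda$ in the hook $\lambda_{k+1}\leqslant k$. Subquotients and extensions of small representations are small. By the Littlewood--Richardson rule, so are their tensor products.

\begin{theorem}\label{ThSmall}
The ideal $\cD$ is small. If $\Gamma$ is a T-ideal and $\Gamma\not\subseteq\cD$, then $\cA/\Gamma$ is small.
\end{theorem}

A $\mathbb Z_2$-graded algebra is a \textit{superalgebra of a variety} if its Grassmann envelope lies in this variety. Equivalently, it satisfies the multilinear identities of the variety with the signs given by the Koszul rule. Let $Y$ be a set of even and odd variables. Put
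$$W(Y):=\bigoplus_n W_n\otimes_{FS_n}(FY)^{\otimes n},$$
where $S_n$ permutes the tensor factors with the Koszul signs. The functor $W\mapsto W(Y)$ is exact and respects tensor products. The algebra $\cA(Y)$ is the free alternative superalgebra on $Y$. For a T-space $\Gamma$, the space $\Gamma(Y)$ is spanned by all values in $\cA(Y)$ of the signed multilinear elements of $\Gamma$. Hence it is invariant under even derivations. For a T-ideal $\Gamma$, the quotient $\cA(Y)/\Gamma(Y)$ is the free superalgebra of the corresponding variety.

By the hook theorem~\cite{BereleRegev}, if $Y$ has at least $k$ even and $k$ odd elements and all constituents of all $W_n$ satisfy $\lambda_{k+1}\leqslant k$, then
\begin{equation}\label{EqHook}
W(Y)=0\quad\text{implies}\quad W=0.
\end{equation}

\begin{theorem}\label{ThNoether}
Let $\Gamma\not\subseteq\cD$ be a T-ideal, let $Y$ be finite, and let $\Phi=\cA(Y)/\Gamma(Y)$. Denote by $\fg$ the Lie algebra of all even derivations $\delta$ of $\Phi$ with $\delta Y\subseteq\Phi^2$. Then $\Phi^{\otimes s}$ is a Noetherian $\fg$-module for every $s\geqslant 0$.
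\end{theorem}

\begin{remark}
We do not invoke the finite basis theorems of Kemer and Iltyakov in the proof of Theorem~\ref{ThMain}. Both are special cases of it.
\end{remark}

We prove Theorem~\ref{ThSmall} in Section~\ref{SecOperators}, and Theorems~\ref{ThNoether} and~\ref{ThMain} in Section~\ref{SecTensor}.

\section{Applications}

\begin{theorem}\label{ThTspace}
Every T-space of $\cA$ is finitely generated as a T-space.
\end{theorem}
\begin{proof}
Consider an ascending chain of T-spaces. Its intersections with $\cD$ stabilize by Theorem~\ref{ThMain}. Its images in $\cA/\cD$ stabilize because T-spaces of the free associative algebra in characteristic $0$ are finitely generated~\cite{Shchigolev}. Hence the chain stabilizes.
\end{proof}

\begin{example}
The nucleus and the center of $\cA$ are T-spaces. Thus each of them is spanned by the values of finitely many polynomials.
\end{example}

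A variety has \textit{finite basic superrank} if it is generated by the Grassmann envelope of a finitely generated superalgebra. This notion was introduced in~\cite{KuzShest}, where the basic superranks of the variety of metabelian alternative algebras were computed.

\begin{theorem}
Every variety of alternative algebras over a field of characteristic $0$, including the variety of all alternative algebras, has finite basic superrank.
\end{theorem}
\begin{proof}
Let $\Gamma$ be the T-ideal of the variety, and let $Y$ have $k$ even and $k$ odd elements, where $k\geqslant 2$ is large. Let $\Gamma'\supseteq\Gamma$ be the T-ideal of identities of the Grassmann envelope of $\cA(Y)/\Gamma(Y)$. Then $\Gamma'(Y)=\Gamma(Y)$. If $\Gamma\not\subseteq\cD$, then $\Gamma'=\Gamma$ by Theorem~\ref{ThSmall} and~\eqref{EqHook}. If $\Gamma\subseteq\cD$, then two even variables generate a free associative subalgebra of the envelope. Hence $\Gamma'\subseteq\cD$, and Theorem~\ref{ThSmall} and~\eqref{EqHook} apply again.
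\end{proof}

\begin{remark}
Theorem~\ref{ThSmall} also gives $n!\leqslant\dim\cA_n\leqslant n!+C^{n+1}$ for some constant $C$.
\end{remark}

\section{Multiplication operators and $S_n$-cocharacters}\label{SecOperators}

Define operators on $\cA$ by $L_av=av$, $R_av=va$, $P_a=L_a+R_a$ and $\omega(a,b)v=(a,b,v)$. Alternativity means that
\begin{equation}\label{EqOmega}
\omega(a,b)=-\omega(b,a)=L_{ab}-L_aL_b=[L_a,R_b]=R_bR_a-R_{ab}.
\end{equation}
We use the following classical facts; see~\cite{Schafer, ZSSS}. Two elements always generate an associative subalgebra (Artin's theorem). The operator
\begin{equation}\label{EqInner}
L_{[a,b]}-R_{[a,b]}-3\omega(a,b)
\end{equation}
is a derivation. The element $[a,b]^4$ lies in the nucleus $\{n\mid (n,\cA,\cA)=0\}$ (Kleinfeld's theorem). Finally,
\begin{gather}
\omega(a\circ b,c)=P_a\omega(b,c)+P_b\omega(a,c),\qquad P_{[a,b]}\,\omega(a,b)=0,\label{EqJordan}\\
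6(a,b,c)=[[a,b],c]+[[b,c],a]+[[c,a],b],\label{EqJacobian}\\
\cD=(\cA,\cA,\cA)+(\cA,\cA,\cA)\cA.\label{EqD}
\end{gather}

We claim that the following congruences hold modulo $L_\cD+R_\cD$:
\begin{gather}
[\omega(a,b),L_c]\equiv-\omega([a,b],c),\qquad [\omega(a,b),R_c]\equiv\omega([a,b],c),\label{EqComm}\\
\omega(ab,c)+\omega(bc,a)+\omega(ca,b)\equiv 0.\label{EqCyclic}
\end{gather}
We may take $a,b,c$ to be distinct variables. First work modulo $L_\cA+R_\cA$. By~\eqref{EqOmega}, $[L_a,L_b]\equiv[R_a,R_b]\equiv-2\omega(a,b)$. The commutators of the derivation~\eqref{EqInner} with $L_c$ and $R_c$ are congruent to $0$, and this gives~\eqref{EqComm}. Now sum the Jacobi identity
$$[[L_a,L_b],R_c]=[L_a,\omega(b,c)]+[L_b,\omega(c,a)]$$
over the cyclic permutations of $a,b,c$, using $[L_a,L_b]=L_{[a,b]}-2\omega(a,b)$. If $\Sigma$ denotes the cyclic sum of $\omega([a,b],c)$, we get $\Sigma-2\Sigma\equiv2\Sigma$, so $\Sigma\equiv0$. The cyclic sum of $\omega(a\circ b,c)$ is zero, being the linearization of $\omega(a^2,a)=0$. This gives~\eqref{EqCyclic}. In each congruence, the difference of the two sides is thus an operator $L_p+R_q$ with $p,q$ polynomials in $a,b,c$. It maps a fourth variable $v$ into $\cD$, so $pv+vq=0$ in the free associative algebra. Hence $p,q\in\cD$, as claimed.

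Let $M_n$ be the span of the products of at most $n$ operators $L_a,R_a$, with $M_0=F\cdot\id$. Denote by $l_a,r_a,p_a$ the classes of $L_a,R_a,P_a$ in degree $1$ of the algebra $\gr M=\bigoplus_n M_n/M_{n-1}$. By~\eqref{EqOmega} and~\eqref{EqCyclic}, the class of $\omega(a,b)$ in degree $2$ is $-l_al_b$, and
\begin{gather}
l_al_b=-l_bl_a=r_ar_b,\qquad l_ar_b=r_bl_a-l_al_b,\qquad [p_a,p_b]=2l_al_b,\label{EqGr}\\
l_{ab}l_c=l_al_{bc}+l_bl_{ca}.\label{EqGrCyclic}
\end{gather}

\begin{lemma}\label{LemSpan}
For $n\geqslant2$, the space $M_n/M_{n-1}$ is spanned by the elements $t_a\,l_{x_{i_1}}\cdots l_{x_{i_{n-2}}}\,l_b$, where $t\in\{l,r\}$ and $a,b\in\cA$. They are skew-symmetric in $x_{i_1},\ldots,x_{i_{n-2}}$.
\end{lemma}
\begin{proof}
Using~\eqref{EqGr}, move the letters $r$ to the left and replace $rr$ with $ll$. This expresses any word through the words $t_{a_1}l_{a_2}\cdots l_{a_n}$. By~\eqref{EqGrCyclic} and induction on the degree of a monomial $u$, every product $l_ul_c$ is a linear combination of products $l_xl_{c'}$ with $x\in X$. Apply this at the positions $2,\ldots,n-1$ in turn.
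\end{proof}

Let $\cH$ be the T-ideal generated by $\bigl[[x_1,x_2]^4,[x_3,x_4]^4\bigr]$, and put $\cB=\cA/\cH$. Note that $\cH\not\subseteq\cD$. The next lemma is a standard computation with the nucleus.

\begin{lemma}\label{LemNucleus}
The maps $a\otimes b\otimes c\mapsto(a,b,c)$ and $a\otimes b\otimes c\otimes d\mapsto(a,b,c)d$ induce a surjection $\cB^{\otimes3}\oplus\cB^{\otimes4}\to\cD$.
\end{lemma}
\begin{proof}
Every algebra satisfies
$$(ab,c,d)-(a,bc,d)+(a,b,cd)=a(b,c,d)+(a,b,c)d.$$
Hence the nucleus is a subalgebra and, by skew-symmetry, each of its elements $n$ satisfies
$$(na,b,c)=(an,b,c)=n(a,b,c)=(a,b,c)n.$$
Let $U$ be the set of elements of the nucleus that annihilate all associators. Take $n\in U$, $a\in\cA$ and an associator $s$. Then $na$ and $an$ lie in the nucleus, $(an)s=a(ns)=0$, and $(na)s=s(na)=(sn)a=0$. Thus $U$ is an ideal.

If $n,m$ lie in the nucleus, then $ms$ is an associator, so $(nm)s=n(ms)=(ms)n=m(sn)=(mn)s$. Therefore $[n,m]\in U$. By Kleinfeld's theorem, $\cH\subseteq U$, so the maps are well defined. Surjectivity is~\eqref{EqD}.
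\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThSmall}]
Let $\cO$ be the T-ideal of identities of the split octonions. The radical of $\cA$ equals $\cO\cap\cD$ (see \cite{Shestakov} and \cite[Chapter~13]{ZSSS}), and it is nilpotent~\cite{ZelShest}. Squares of commutators of octonions are scalars, so $\cH\subseteq\cO$. Hence
$$N:=\bigl(\cO\cap(\cD+\cH)\bigr)/\cH=\bigl((\cO\cap\cD)+\cH\bigr)/\cH$$
is a nilpotent ideal of $\cB$. The algebra $\bar\cB=\cB/N$ embeds into $\cA/\cO\oplus\cA/(\cD+\cH)$. The first summand is small because the octonions are finite dimensional. The second is a relatively free associative PI-algebra, and such algebras are small by the theorems of Regev and Amitsur--Regev~\cite[Chapter~4]{GiaZai}. Thus $\bar\cB$ is small.

Let $G$ be a $GL(FX)$-invariant complement of $N\cB+\cB N$ in $N$. It embeds into $\cB^2/(N\cB+\cB N)$, which is a quotient of $\bar\cB\otimes\bar\cB$. Hence $G$ is small. By induction on the degree, $G$ generates $N$ as an ideal.

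In an alternative algebra the square of an ideal is an ideal. Filter $N/N^2$ by the images of the spaces $M_nG$. Multiplications by elements of $N$ vanish on $N/N^2$. By Lemma~\ref{LemSpan}, the associated graded space is a quotient of a finite direct sum of copies of
$$G,\qquad\bar\cB\otimes G,\qquad\bar\cB\otimes\Lambda(FX)\otimes\bar\cB\otimes G.$$
The exterior algebra $\Lambda(FX)$ is small, so $N/N^2$ is small. For $j\geqslant2$, the space $N^j/N^{j+1}$ is a quotient of $\bigoplus_{0<i<j}N^i/N^{i+1}\otimes N^{j-i}/N^{j-i+1}$, and is small by induction. Since $N$ is nilpotent, $\cB$ is small. By Lemma~\ref{LemNucleus}, so is $\cD$.

If $\Gamma\not\subseteq\cD$, then $\cA/\Gamma$ is an extension of the relatively free associative PI-algebra $\cA/(\Gamma+\cD)$ by a quotient of $\cD$. Both are small.
\end{proof}

Next we show that the operators $\omega(a,b)$ are central modulo an ideal that consists of short words. Let $\Omega$ be the span of all operators $\omega([a,b],c)$, and let $\fJ$ be the ideal of $\bigcup_nM_n$ generated by $\Omega+L_\cD+R_\cD$. By~\eqref{EqComm}, every $\omega(a,b)$ is central modulo $\fJ$.

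\begin{lemma}\label{LemShort}
$\fJ\subseteq M_4$.
\end{lemma}
\begin{proof}
Put
$$\fJ_n=\sum_{i+j=n-1}M_i(L_\cD+R_\cD)M_j+\sum_{i+j=n-2}M_i\,\Omega\,M_j\subseteq M_n.$$
We first establish two inclusions:
\begin{equation}\label{EqTwo}
\omega(\cD,\cA)\subseteq\Omega+\fJ_1,\qquad P_e\,\Omega\subseteq\fJ_2\quad(e\in\cA).
\end{equation}

Consider $f(a,b,c,d)=\omega([a,b]c,d)$ modulo $\Omega+\fJ_1$. Applying~\eqref{EqCyclic} to $[a,b],c,d$, we see that $f$ is skew-symmetric in $c,d$. By~\eqref{EqJacobian}, associators lie in $[\cA,\cA]$, so $[a,b]c-[b,c]a\in[\cA,\cA]$. Thus $f$ is invariant under the cyclic permutations of $a,b,c$, and hence is skew-symmetric in all four arguments. It vanishes when $d$ is a commutator, and therefore also when $a$ is a commutator. Now~\eqref{EqJacobian} and~\eqref{EqD} give the first inclusion.

Consider $g(a,b,c,e)=P_e\,\omega([a,b],c)$ modulo $\fJ_2$. It is skew-symmetric in $a,b$ and, by~\eqref{EqJordan}, in $c,e$. Its cyclic sum over $a,b,c$ vanishes by~\eqref{EqCyclic}. These are the symmetries of a curvature tensor, so $g=0$ as soon as $g(a,b,a,b)=0$ for all $a,b$. By~\eqref{EqJordan},
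$$P_b\,\omega([a,b],a)=\omega(b\circ[a,b],a)-P_{[a,b]}\,\omega(b,a)=\omega([a,b^2],a)\in\Omega.$$
This gives the second inclusion.

The space $\bigoplus_n\fJ_n/\fJ_{n-1}$ is a bimodule over $\gr M$. It is generated by the classes $l_d,r_d$ ($d\in\cD$) in degree $1$, which we call marked letters, and by the image $\bar\Omega$ of $\Omega$ in degree $2$. Since $\cD$ is an ideal, relations~\eqref{EqGr} hold in this bimodule when one of the subscripts is marked. Hence a word of length $n\geqslant3$ with a marked letter is a combination of such words of the form $t_{a_1}l_{a_2}\cdots l_{a_n}$. Since $r_{a_1}l_{a_2}l_{a_3}=l_{a_1}l_{a_2}r_{a_3}$, each of them can be written so that the marked letter is one of two adjacent letters $l$. The product of these two letters lies in $\bar\Omega$ by~\eqref{EqTwo}.

By~\eqref{EqComm}, the elements of $\bar\Omega$ commute with $\gr M$. Therefore
$$\fJ_n/\fJ_{n-1}=(M_{n-2}/M_{n-3})\,\bar\Omega\qquad(n\geqslant3).$$
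By~\eqref{EqTwo} we have $p_e\bar\Omega=0$, whence $l_al_b\bar\Omega=0$ by~\eqref{EqGr}. For $n\geqslant5$, the space $M_{n-2}/M_{n-3}$ is spanned by words that end with two letters $l$. Hence $\fJ_n=\fJ_{n-1}$ for $n\geqslant5$.
\end{proof}

From now on, $\Gamma$, $Y$, $\Phi$ and $\fg$ are as in Theorem~\ref{ThNoether}. The symbols $L_a$, $R_a$, $\omega(a,b)$, $M_n$ and $\fJ$ now refer to operators on $\Phi$, where $R_av=(-1)^{|a||v|}va$ for homogeneous $a,v$. Relations~\eqref{EqOmega} and~\eqref{EqComm} and Lemmas~\ref{LemSpan} and~\ref{LemShort} amount to multilinear identities, so they hold in $\Phi$ with the Koszul signs. Let $\sigma$ be the parity automorphism of $\Phi$, and let $M\subseteq\End_F(\Phi)$ be the algebra with $1$ generated by $\sigma$ and all $L_a,R_a$. By an \textit{ideal} of a superalgebra we mean a $\mathbb Z_2$-graded ideal. Thus the ideals of $\Phi$ are its $M$-submodules.

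\begin{lemma}\label{LemPI}
The algebra $M$ is a finitely generated PI-algebra. Moreover, if $\nu=|Y|+4$, then $MN=M_\nu N$ for every $\mathbb Z_2$-graded $\fg$-submodule $N\subseteq\Phi$.
\end{lemma}
\begin{proof}
By~\eqref{EqOmega}, $M$ is generated by $\sigma$ and the $L_y,R_y$ with $y\in Y$.

If $n>\nu$, some $y\in Y$ is repeated in the word $t_al_{y_1}\cdots l_{y_{n-2}}l_b$. For even $y$ we have $l_y^2=0$, while for odd $y$ the element $l_y^2$ commutes with all $l_c$. Hence
\begin{equation}\label{EqLong}
M_n\subseteq M_{n-1}+\sum_{y\in Y\text{ odd}}M_{n-2}L_y^2\qquad(n>\nu).
\end{equation}
For odd $y$, the signed form of~\eqref{EqInner} is the derivation $\Delta_y=2L_{y^2}-2R_{y^2}-3\omega(y,y)$, which lies in $\fg$. Modulo $M_1$ we have $\omega(y,y)\equiv-L_y^2$ and $\Delta_y\equiv3L_y^2$. By~\eqref{EqLong} and induction,
$$M=(M_\nu+M_\nu\sigma)\,U_1=(M_\nu+M_\nu\sigma)\,U_2,$$
where $U_1$ and $U_2$ are the algebras with $1$ generated by the $\Delta_y$ and by the $\omega(y,y)$, respectively. The first equality gives $MN=M_\nu N$.

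We claim that some nonzero multilinear associative polynomial $\varphi$ vanishes on $M_\nu+M_\nu\sigma$. This space is spanned by words in $L_a,R_a,\sigma$ with homogeneous subscripts. If we record only the parities of the subscripts, these words fall into a finite number $q$ of types. Fix $n$ types and a parity of $v$. Form words $w_1,\ldots,w_n$ of these types, taking $v$ and all the subscripts to be distinct generators of a free superalgebra of our variety. By Theorem~\ref{ThSmall}, the equality
$$\sum_{\pi\in S_n}\alpha_\pi w_{\pi(1)}\cdots w_{\pi(n)}v=0$$
imposes at most $C^{\nu n+2}$ linear conditions on the $\alpha_\pi\in F$. For large $n$ we have $2q^nC^{\nu n+2}<n!$, so all these conditions have a common nonzero solution. This proves the claim.

By Lemma~\ref{LemShort}, $\varphi$ vanishes on the ideal $\fJ+\fJ\sigma$ of $M$. Modulo this ideal $U_2$ is central, so $\varphi$ vanishes on the quotient as well. Hence $M$ is a PI-algebra.
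\end{proof}

An element is called \textit{central} if it commutes and associates with all elements in the ordinary, unsigned sense.

\begin{lemma}\label{LemCenter}
Let $A$ be a homomorphic image of the superalgebra $\Phi$ that has no nonzero ideals with zero square. Then every nonzero ideal $B$ of $A$ contains a nonzero even central element of $A$.
\end{lemma}
\begin{proof}
Being semiprime, $A$ is a subdirect product of prime superalgebras. By~\cite{ZelShest}, a prime alternative superalgebra in characteristic $0$ is either associative or a Cayley--Dickson ring, i.e.\ a central order in an octonion algebra, with zero odd part.

Suppose that $B$ has a nonzero image in a Cayley--Dickson factor. This image spans the octonion algebra over its center and is Zariski dense in it. The polynomial $(x_1,x_2,x_3)^2$ takes central values on octonion algebras and does not vanish on them identically. Hence $(a,b,c)^2\ne0$ for some even $a,b,c\in B$. This element is central in every factor.

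Otherwise, $B$ embeds into the image $A'$ of $A$ in the product of the associative factors. If $I$ is a nilpotent ungraded ideal of $A'$, then $I+\sigma I$ is a nilpotent graded one. Thus $A'$ is semiprime as an ungraded algebra. It is a PI-algebra, since $a\mapsto L_a$ embeds it into a quotient of $M$. By Rowen's theorem, every nonzero ideal of a semiprime PI-algebra meets the center~\cite[Chapter~13]{McRob}. So the image of $B$ contains a nonzero central element, which we may take to be homogeneous. Its square is even and nonzero, and the preimage of this square in $B$ is central in every factor.
\end{proof}

\section{Tensor powers and the finite basis}\label{SecTensor}

In the proof of Theorem~\ref{ThNoether}, alternativity enters only through Lemmas~\ref{LemPI} and~\ref{LemCenter}.

The algebra $\Phi$ is graded by degree and has finite dimensional components. The Lie algebra $\fg$ is spanned by homogeneous derivations of positive degree. By the usual argument with leading terms, a non-negatively graded $\fg$-module is Noetherian if its graded submodules are finitely generated.

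Let $E$ be the derivation that multiplies each homogeneous element by its degree, and put $\hat\fg=FE\oplus\fg$. This Lie algebra acts on $M$ by commutators. \textit{Invariant} will mean $\hat\fg$-invariant, and a \textit{quotient} will mean a quotient $A$ of $\Phi$ by an invariant ideal. For an invariant ideal $B\subseteq A^2$ put $\fg_B=\{\delta\in\fg\mid\delta A\subseteq B\}$. Then $[\hat\fg,\fg_B]\subseteq\fg_B$. Since $\Phi$ is relatively free, every parity preserving map $Y\to B$ has the form $y\mapsto\delta y$ with $\delta\in\fg_B$.

We call a quotient $A$ \textit{tensor Noetherian} if all the $\fg$-modules $A^{\otimes s}$, $s\geqslant0$, are Noetherian. Let $\cC(A)$ be the class of $\fg$-modules that have a finite filtration whose factors are subquotients of such tensor powers. It is closed under subquotients, extensions and tensor products. Hence, if $A$ is tensor Noetherian, so is every quotient that belongs to $\cC(A)$.

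By Lemma~\ref{LemPI}, the following facts about finitely generated PI-algebras apply to $M$.
\begin{enumerate}
\item[(P1)] Semiprime ideals of $M$ satisfy the ascending chain condition, and there are finitely many minimal primes over any ideal~\cite{Rowen}. By the Razmyslov--Kemer--Braun theorem~\cite{Braun}, the ideal contains a product of these primes, with repetitions allowed.
\item[(P2)] The minimal primes over an invariant ideal are invariant~\cite[Section~3.3]{Dixmier}.
\item[(P3)] Let $\fp$ be a prime ideal, let $Z$ be the center of $\bar M=M/\fp$, and let $K$ be the field of fractions of $Z$. Then $Q=K\bar M$ is a finite dimensional central simple $K$-algebra. Let $T\subseteq K$ be the $F$-algebra generated by the reduced traces of the elements of $\bar M$; it contains $Z$. Then $T$ is finitely generated, $T\bar M$ is a finite $T$-module, and $\fc_0=\{c\in T\mid cT\subseteq\bar M\}$ is a nonzero ideal of $T$ \cite[Sections~13.6 and~13.9]{McRob}.
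\end{enumerate}

If $\fp$ is invariant, the action of $\hat\fg$ extends to $Q$ and commutes with the trace, so $T$ and $\fc_0$ are invariant. Suppose in addition that $B$ is an invariant ideal of a quotient $A$, that $\fp B=0$, and that $B$ is torsion-free over $Z$. Then $B$ lies in the $Q$-module $KB=K\otimes_ZB$, and the action of $\hat\fg$ extends to $KB$ by the Leibniz rule. The space
\begin{equation}\label{EqI}
I=\fc_0B\subseteq B
\end{equation}
is a $T$-submodule of $KB$. Since $T$ commutes with $M$, the space $\fc I$ is an invariant ideal of $A$ for every invariant ideal $\fc$ of $T$.

In the next two lemmas, $T$ is any finitely generated commutative algebra with $1$ on which $\fg$ acts by derivations, and $\fc$ is a $\fg$-invariant ideal of $T$. A \textit{$(T,\fg)$-module} is a module over both $T$ and $\fg$ such that $\delta(tw)=\delta(t)w+t\delta w$.

\begin{lemma}\label{LemAR}
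Let $W$ be a $(T,\fg)$-module finite over $T$, and let $U$ be a non-negatively graded Noetherian $\fg$-module. Then $W\otimes U$ is a Noetherian $(T,\fg)$-module. For each of its $(T,\fg)$-submodules $N$ and each $j$, there exists $k$ such that $N\cap(\fc^kW\otimes U)\subseteq\fc^jN$.
\end{lemma}
\begin{proof}
Take leading terms with respect to the degree in $U$ alone. If $\delta\in\fg$ is homogeneous, then $1\otimes\delta$ raises this degree, while $\delta\otimes1$ preserves it. Hence the leading terms of a $(T,\fg)$-submodule span a subspace invariant under $T\otimes1$ and $1\otimes\fg$. Strict inclusions are preserved by this operation. For these two commuting actions, $W\otimes U$ is a quotient of a finite direct sum of copies of $U[t_1,\ldots,t_r]$, where the $t_i$ correspond to generators of $T$. The latter module is Noetherian by Hilbert's basis theorem for modules. This proves the first assertion.

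Apply it to the Rees algebra $\bigoplus_k\fc^k$ and its module $\bigoplus_k\fc^kW$. The submodule $\bigoplus_k\bigl(N\cap(\fc^kW\otimes U)\bigr)$ is then generated by its components with $k\leqslant k_0$ for some $k_0$. Since $\fg$ preserves each component, $k=k_0+j$ has the required property.
\end{proof}

\begin{lemma}\label{LemMain}
Let $A$ be a quotient, and let $I\subseteq A^2$ be an invariant ideal that is a $(T,\fg)$-module finite over $T$. Put $I_q=\fc^qI$. Let $\cL\subseteq\End_F(I)$ be a finite left $T$-submodule, and let $\varepsilon\in\cL$. Suppose that, for all $q\geqslant0$,
\begin{enumerate}
\item[(a)] $I_q$ is an invariant ideal and $A/I_q$ is tensor Noetherian;
\item[(b)] $[\fg,\cL]\subseteq\cL$ and $\cL I_q\subseteq I_q$;
\item[(c)] $\varepsilon$ acts on each homogeneous component of $I$ as a positive integer;
\item[(d)] for every $c\in\fc^{q+1}$, some $\delta\in\fg_{I_q}$ acts on $I$ as $c\varepsilon$.
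\end{enumerate}
Then $A$ is tensor Noetherian.
\end{lemma}
\begin{proof}
We show by induction on $m$ that the module
$$V=I^{\otimes m}\otimes(A/I_p)^{\otimes s}$$
is Noetherian for all $p$ and $s$. This suffices, because each tensor power of $A$ has a finite filtration with such factors, where $p=0$. The case $m=0$ is~(a). Let $m\geqslant1$, and let $N$ be a graded submodule of $V$.

The finite $T$-module $W=\Hom_T(\cL,I)$ is a $(T,\fg)$-module under the action $(\delta w)(\ell)=\delta(w(\ell))-w([\delta,\ell])$. The map
$$d\colon I\to W,\qquad(df)(\ell)=\ell f,$$
commutes with $\fg$. Evaluation at generators of $\cL$ embeds $W$ into some $I^{\oplus r}$, and $d(I_q)\subseteq W\cap\fc^qI^{\oplus r}$ by~(b). By the ordinary Artin--Rees lemma, for each $k$ we have
\begin{equation}\label{EqDeep}
d(I_q)\subseteq\fc^kW\quad\text{for all sufficiently large }q.
\end{equation}

Let $V^{(j)}$ be obtained from $V$ by replacing the $j$th factor $I$ with $W$. Put $\widetilde V=\bigoplus_{j=1}^mV^{(j)}$, where $T$ acts on each summand through $W$. Let $\nabla\colon V\to\widetilde V$ be the $\fg$-homomorphism whose $j$th component applies $d$ to the $j$th factor. We have $\widetilde V\cong W^{\oplus m}\otimes U$, where $U=I^{\otimes(m-1)}\otimes(A/I_p)^{\otimes s}$ is Noetherian by induction. By Lemma~\ref{LemAR}, there exist a finitely generated graded submodule $N_0\subseteq N$ and a number $k$ such that
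\begin{equation}\label{EqN0}
T\nabla N=T\nabla N_0,\qquad T\nabla N\cap\fc^k\widetilde V\subseteq\fc^{p+1}\nabla N_0.
\end{equation}
Choose $q\geqslant p$ as in~\eqref{EqDeep}, and put $V'=I_q^{\otimes m}\otimes(A/I_p)^{\otimes s}$.

Define a linear map $e\colon\widetilde V\to V$ by replacing the factor $w\in W$ with $w(\varepsilon)$ in each summand. For $c\in T$ and $f\in V$, the element $e(c\nabla f)$ is the sum over $j$ of the results of applying $c\varepsilon$ to the $j$th factor of $f$. If $c\in\fc^{p+1}$, this sum equals $\delta f$ for the derivation $\delta\in\fg_{I_p}$ given by~(d), because $\delta$ vanishes on $A/I_p$. Hence
\begin{equation}\label{EqEval}
e(\fc^{p+1}\nabla N_0)\subseteq N_0.
\end{equation}

By~(c), the operator $\theta=e\nabla$ multiplies each tensor product of homogeneous elements by a positive integer. Since the characteristic is $0$, it is injective. It also preserves degrees and the subspace $V'$. By~\eqref{EqDeep}, \eqref{EqN0} and~\eqref{EqEval},
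$$\theta(N\cap V')\subseteq N_0\cap V'\subseteq N\cap V'.$$
The homogeneous components are finite dimensional, so $N\cap V'=N_0\cap V'$.

Finally, $V/V'$ embeds into a direct sum of $m$ copies of $I^{\otimes(m-1)}\otimes(I/I_q)\otimes(A/I_p)^{\otimes s}$. This module is a subquotient of $I^{\otimes(m-1)}\otimes(A/I_q)^{\otimes(s+1)}$, which is Noetherian by induction. Thus $N/(N\cap V')$ is finitely generated. Since $N\cap V'\subseteq N_0$, the module $N$ is finitely generated too.
\end{proof}

We now turn to extensions by ideals with zero square.

\begin{lemma}\label{LemTrivial}
Let $B\subseteq A^2$ be an invariant ideal of a quotient $A$ such that $B^2=0$ and $\fg_BB=0$. If $\bar A=A/B$ is tensor Noetherian, then so is $A$.
\end{lemma}
\begin{proof}
It is enough to show that $B\in\cC(\bar A)$. The module $B/(AB+BA)$ lies in $A^2/(AB+BA)$, which is a homomorphic image of $\bar A\otimes\bar A$. Hence $B=N+AB+BA$, where the $\fg$-module $N$ is generated by finitely many elements homogeneous in both degree and parity. By induction on the degree, $B=MN$. By Lemma~\ref{LemPI}, $B=M_\nu N$. Since $B^2=0$, it follows that $B$ is a homomorphic image of a finite direct sum of modules $\bar A^{\otimes i}\otimes N$, $i\leqslant\nu$. It remains to show that every $f\in B$ homogeneous of degree $n$ lies in a submodule of $A$ that belongs to $\cC(\bar A)$.

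The parity preserving maps $v\colon Y\to A$ form a $\fg$-module under $(\delta v)(y)=\delta(v(y))$. Let $\iota$ be the map $y\mapsto y$. Let $V_2$ and $V_B$ consist of the maps with values in $A^2$ and in $B$, respectively, and put $V=F\iota+V_2$. These are $\fg$-modules, $V_2=\fg\iota$, and $V_B=\fg_B\iota$. Lift $f$ to $\tilde f\in\Phi$ of degree $n$. Polarizing the map $v\mapsto\tilde f(v)$, we obtain a symmetric $\fg$-homomorphism $\varphi\colon V^{\otimes n}\to A$ with $\varphi(\iota,\ldots,\iota)=f$. We claim that, for $0\leqslant j\leqslant n-1$,
$$\varphi(b,u_1,\ldots,u_j,\iota,\ldots,\iota)=0\qquad(b\in V_B,\ u_i\in V_2).$$
For $j=0$, write $b=\delta\iota$ with $\delta\in\fg_B$. Then $n\varphi(b,\iota,\ldots,\iota)=\delta f=0$. Suppose the claim holds for some $j<n-1$, and apply $\delta\in\fg$ to it. The terms containing $\delta b$ or $\delta u_i$ vanish by the claim for $j$. What remains is
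$$(n-1-j)\,\varphi(b,u_1,\ldots,u_j,\delta\iota,\iota,\ldots,\iota)=0,$$
which is the claim for $j+1$.

Thus $\varphi$ factors through $(V/V_B)^{\otimes n}$. Since $V/V_B\subseteq\bar A^{Y}$, the image of $\varphi$ belongs to $\cC(\bar A)$.
\end{proof}

\begin{lemma}\label{LemSquareZero}
Let $B$ be an invariant ideal of a quotient $A$ such that $B^2=0$. If $A/B$ is tensor Noetherian, then so is $A$.
\end{lemma}
\begin{proof}
The module $A/(B\cap A^2)$ embeds into $A/B\oplus A/A^2$, and $A/A^2$ is a finite dimensional trivial module. So we may assume that $B\subseteq A^2$.

By (P1) and (P2), there is a chain of invariant ideals
\begin{equation}\label{EqChain}
B\supseteq\fp_1B\supseteq\fp_2\fp_1B\supseteq\dots\supseteq\fp_r\cdots\fp_1B=0,
\end{equation}
where the $\fp_i$ are invariant primes containing $\Ann_MB$. Hence it is enough to treat the case in which $B$ is annihilated by an invariant prime $\fp$. By Noetherian induction, we may assume the lemma for all strictly larger invariant primes. By~\eqref{EqChain}, it then holds for all ideals whose annihilator strictly contains $\fp$. So let $\Ann_MB=\fp$, and use the notation of (P3).

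Let $\pi_y=\frac12(1+(-1)^{|y|}\sigma)$ be the projection onto the parity of $y$. By the Leibniz rule, for each $f\in B$ there exist elements $\partial_yf\in\bar M\pi_y$, the analogs of Fox derivatives, such that
\begin{equation}\label{EqFox}
\delta f=\sum_{y\in Y}(\partial_yf)\,\delta y\qquad\text{for all }\delta\in\fg_B.
\end{equation}
They are unique, because the $\delta y$ range independently over $\pi_yB$ and $B$ is a faithful $\bar M$-module. Since $B^2=0$, the actions of $\fg_B$ and $M$ on $B$ commute. Hence $\partial=(\partial_y)_{y\in Y}\colon B\to\bar M^Y$ is $M$-linear. Its kernel $B_0=\{f\in B\mid\fg_Bf=0\}$ is an invariant ideal. By Lemma~\ref{LemTrivial}, it suffices to prove that $A/B_0$ is tensor Noetherian. Passing to $A/B_0$, we may assume that $\partial$ is injective and $B\ne0$. Formula~\eqref{EqFox} remains valid.

Now $B$ is torsion-free over $Z$. The ideal $I$ from~\eqref{EqI} embeds into $(T\bar M)^Y$, so it is finite over $T$. Since $Q$ is simple Artinian, the embedding $\partial\colon KB\to Q^Y$ has a $Q$-linear left inverse $\varkappa$. We do not require $\varkappa$ to commute with $\fg$. Let $e_y$ be the image under $\pi_y\varkappa$ of the basis vector of $Q^Y$ indexed by $y$. Then
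\begin{equation}\label{EqSplit}
f=\sum_{y\in Y}(\partial_yf)\,e_y\qquad\text{for all }f\in B.
\end{equation}

Let $\fc$ be the set of all $c\in\fc_0$ such that some $\delta\in\fg_I$ acts on $I$ as multiplication by $c$. Choose $0\ne c\in\fc_0$ with $ce_y\in I$ for all $y$. By~\eqref{EqFox} and~\eqref{EqSplit}, the derivation $y\mapsto ce_y$ acts on $I$ as $c$. Thus $\fc\ne0$.

Suppose that $\delta\in\fg_I$ acts on $I$ as $c\in\fc$. For $t\in T$, the derivation $y\mapsto t\,\delta y$ acts as $tc$ by~\eqref{EqFox}, and it lies in $\fg_{\fc^qI}$ when $t\in\fc^q$. For $\eta\in\hat\fg$, the derivation $[\eta,\delta]$ acts as $\eta(c)$. Therefore $\fc$ is an invariant ideal of $T$, and conditions (b)--(d) of Lemma~\ref{LemMain} hold with $\varepsilon=\id_I$ and $\cL=T\varepsilon$.

The ideal $B/\fc^qI$ of $A/\fc^qI$ is annihilated by the nonzero subset $\fc^{q+1}$ of $\bar M$. Hence its annihilator strictly contains $\fp$, and $A/\fc^qI$ is tensor Noetherian by the induction hypothesis. This is condition~(a), and Lemma~\ref{LemMain} completes the proof.
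\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThNoether}]
For a quotient $A$, let $J(A)$ be the intersection of the primes of $M$ that contain $\Ann_MA$. By (P1) and (P2), it is invariant and acts nilpotently on $A$. Suppose that $\Phi$ is not tensor Noetherian. Among the quotients that are not tensor Noetherian, choose $A$ with $J=J(A)$ maximal.

We first reduce to the case in which $A$ has no nonzero ideals with zero square. Let $N$ be the sum of all ideals $B$ of $A$ such that the multiplications by elements of $B$ lie in the image of $J$ in $\End_F(A)$. If $B$ is such an ideal, so is $B+\eta B$ for $\eta\in\hat\fg$. Hence $N$ is invariant. Since $(J^iN)^2\subseteq J^{i+1}N$, repeated use of Lemma~\ref{LemSquareZero} shows that $A/N$ is not tensor Noetherian. By maximality, $J(A/N)=J$. Let $B\supseteq N$ be an ideal with $B^2\subseteq N$. The elements of $M$ that map $A$ into $B$ and $B$ into $N$ form an ideal whose square annihilates $A/N$. This ideal lies in $J$ and contains the multiplications by elements of $B$. Hence $B=N$. We replace $A$ with $A/N$.

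By (P1) and (P2), a product of invariant primes annihilates $A$. The last nonzero term of the corresponding chain~\eqref{EqChain} is an invariant ideal annihilated by an invariant prime. Choose a maximal invariant prime $\fp$ among those that annihilate some nonzero invariant ideal $B$. Replacing $B$ with $B\cap A^2\supseteq B^2\ne0$, we may assume that $B\subseteq A^2$. By~\eqref{EqChain} and the maximality of $\fp$, we have $\Ann_MB=\fp$. In particular, $J\subseteq\fp$. We use the notation of (P3).

By Lemma~\ref{LemCenter}, $B$ contains a nonzero even central element $z$. We have $z^2\ne0$, since otherwise $Fz+Az$ would be an ideal with zero square. Let $\lambda(u)\in\bar M$ be the operator $L_u$ on $B$, where $u\in B$. Then $\lambda(z)$ is a nonzero element of $Z$. The map $\lambda\colon B\to\bar M$ is $Z$-linear, because $Z$ commutes with right multiplications. Its kernel lies in the ideal $B_0=\{u\in B\mid zu=0\}$. For $u\in B_0$ we have $\lambda(z)\lambda(u)=0$, so $\lambda(u)=0$. Thus $B_0^2=0$ and $B_0=0$. Therefore $\lambda$ is injective and $B$ is torsion-free over $Z$. The ideal $I$ from~\eqref{EqI} embeds into $T\bar M$, so it is finite over $T$.

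Let $\fc$ be the set of all $c\in\fc_0$ such that multiplication by $c$ on $I$ extends to an $M$-linear map $\gamma\colon A\to I$. For $c_0\in\fc_0$, the map $u\mapsto c_0(zu)$ shows that $c_0\lambda(z)\in\fc$. Thus $\fc\ne0$. If $\gamma$ corresponds to $c$, then $t\gamma$ corresponds to $tc$ for $t\in T$, and $[\eta,\gamma]$ corresponds to $\eta(c)$ for $\eta\in\hat\fg$. So $\fc$ is an invariant ideal of $T$.

Let $\cL$ be the $T$-span of the operators by which $\hat\fg$ acts on $I$, and let $\varepsilon=E|_I$. Conditions (b) and (c) of Lemma~\ref{LemMain} are clear. An $M$-linear map $\gamma\colon A\to I$ commutes with multiplications, so $\gamma\eta$ is an even derivation $A\to I$ for every $\eta\in\hat\fg$. Such derivations are induced by elements of $\fg_I$, and they form a $T$-submodule of $I^Y$. For $0\ne c\in\fc$, the module $\cL\cong c\cL$ consists of restrictions of these derivations. Hence $\cL$ is finite over $T$. The derivations $t\gamma E$ with $t\in\fc^q$ give condition~(d).

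To check~(a), take $g\in M$ whose image in $\bar M$ is a nonzero element of $\fc$, and a preimage $\tilde z\in\Phi$ of $z$. The operator $g^{q+1}L_{\tilde z}$ maps $A$ into $\fc^{q+1}B\subseteq\fc^qI$, but it does not lie in $\fp$. Hence $J(A/\fc^qI)$ strictly contains $J$, and $A/\fc^qI$ is tensor Noetherian by the choice of $A$.

By Lemma~\ref{LemMain}, $A$ is tensor Noetherian, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThMain}]
Let $\Gamma^{(1)}\subseteq\Gamma^{(2)}\subseteq\dots$ be T-spaces contained in $\cD$. By Theorem~\ref{ThSmall} and~\eqref{EqHook}, there is a finite set $Y$ such that $\Gamma^{(i)}(Y)=\Gamma^{(i+1)}(Y)$ implies $\Gamma^{(i)}=\Gamma^{(i+1)}$. Put $\Phi=\cA(Y)/\cH(Y)$. Lemma~\ref{LemNucleus} gives a surjection $\Phi^{\otimes3}\oplus\Phi^{\otimes4}\to\cD(Y)$. Every $\delta\in\fg$ lifts to an even derivation of $\cA(Y)$, and the surjection intertwines $\delta$ with this lift. Hence the preimages of the $\Gamma^{(i)}(Y)$ are $\fg$-submodules. They stabilize by Theorem~\ref{ThNoether}, and so do the $\Gamma^{(i)}$.

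Now let $\Gamma^{(1)}\subseteq\Gamma^{(2)}\subseteq\dots$ be T-ideals. By the previous paragraph, we may assume that $\Gamma^{(1)}\not\subseteq\cD$. Then $\cA/\Gamma^{(1)}$ is small, so we can choose $Y$ as before. The spaces $\Gamma^{(i)}(Y)/\Gamma^{(1)}(Y)$ are $\fg$-submodules of $\Phi=\cA(Y)/\Gamma^{(1)}(Y)$. They stabilize by Theorem~\ref{ThNoether}, and hence so does the chain.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BereleRegev} A.~Berele, A.~Regev, Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras, \textit{Adv. Math.} \textbf{64} (1987), 118--175.

\bibitem{Braun} A.~Braun, The nilpotency of the radical in a finitely generated PI ring, \textit{J. Algebra} \textbf{89} (1984), 375--396.

\bibitem{Dixmier} J.~Dixmier, \textit{Enveloping algebras}, AMS, Providence, 1996.

\bibitem{Drensky} V.~Drensky, Finite basis problem for varieties of algebraic systems, arXiv:2602.18805.

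\bibitem{FKK} B.~Feigin, A.~Kanel-Belov, A.~Khoroshkin, On Noetherianity of tensor modules and homology of subalgebras of vector fields, arXiv:2211.08510.

\bibitem{GiaZai} A.~Giambruno, M.~Zaicev, \textit{Polynomial identities and asymptotic methods}, AMS, Providence, 2005.

\bibitem{Gordienko} A.\,S.~Gordienko, Asymptotics of $H$-identities for associative algebras with an $H$-invariant radical, arXiv:1212.1321.

\bibitem{Iltyakov} A.\,V.~Iltyakov, Finiteness of the basis of identities of a finitely generated alternative PI-algebra over a field of characteristic zero, \textit{Siberian Math. J.} \textbf{32} (1991), 948--961.

\bibitem{BRV} A.~Kanel-Belov, L.~Rowen, U.~Vishne, Representability of relatively free affine algebras over a Noetherian ring, arXiv:2209.01494.

\bibitem{Kemer} A.\,R.~Kemer, Finite basability of identities of associative algebras, \textit{Algebra and Logic} \textbf{26} (1987), 362--397.

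\bibitem{Kuzmin} A.~Kuz'min, Non-finitely based varieties of right alternative metabelian algebras, arXiv:1502.05431.

\bibitem{KuzShest} A.~Kuz'min, I.~Shestakov, Basic superranks for varieties of algebras, arXiv:1508.05956.

\bibitem{McRob} J.\,C.~McConnell, J.\,C.~Robson, \textit{Noncommutative Noetherian rings}, AMS, Providence, 2001.

\bibitem{Medvedev} Yu.\,A.~Medvedev, Example of a variety of alternative algebras over a field of characteristic 2 that does not have a finite basis of identities, \textit{Algebra i Logika} \textbf{19} (1980), 300--313.

\bibitem{Pchelintsev} S.\,V.~Pchelintsev, An almost Spechtian variety of alternative algebras over a field of characteristic 3, \textit{Sb. Math.} \textbf{191} (2000), 909--925.

\bibitem{Rowen} L.\,H.~Rowen, \textit{Polynomial identities in ring theory}, Academic Press, New York, 1980.

\bibitem{SST} S.\,V~Sam, A.~Snowden, P.~Tosteson, Polynomial representations of the Witt Lie algebra, preprint, 2022.

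\bibitem{Schafer} R.\,D.~Schafer, \textit{An introduction to nonassociative algebras}, Academic Press, New York, 1966.

\bibitem{Shchigolev} V.\,V.~Shchigolev, The finite basis property of T-spaces over fields of characteristic zero, \textit{Izv. Math.} \textbf{65} (2001), 1041--1071.

\bibitem{Shestakov} I.\,P.~Shestakov, Radicals and nilpotent elements of free alternative algebras, \textit{Algebra i Logika} \textbf{14} (1975), 354--365.

\bibitem{Umirbaev} U.\,U.~Umirbaev, The Specht property of a variety of solvable alternative algebras, \textit{Algebra i Logika} \textbf{24} (1985), 226--239.

\bibitem{ZelShest} E.\,I.~Zel'manov, I.\,P.~Shestakov, Prime alternative superalgebras and the nilpotence of the radical of a free alternative algebra, \textit{Math. USSR-Izv.} \textbf{37} (1991), 19--36.

\bibitem{ZSSS} K.\,A.~Zhevlakov, A.\,M.~Slin'ko, I.\,P.~Shestakov, A.\,I.~Shirshov, \textit{Rings that are nearly associative}, Academic Press, New York, 1982.

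\end{thebibliography}

\end{document}
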